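\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Classification of blow-up for the critical point NLS]{Blow-up for the 1D $L^2$ critical Schr\"odinger equation with point nonlinearity: Classification for arbitrary mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $L^2$ critical nonlinear Schr\"odinger equation with focusing point nonlinearity,
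$$i\partial_t\psi+\partial_x^2\psi+\delta|\psi|^2\psi=0 ,$$
and describe every $H^1$ solution that blows up at a finite time $T$, with no restriction on its mass. We prove that (1) the solution splits into exactly one rescaled ground state and a remainder that converges in $L^2$ to a function $\psi^*$, (2) if $\psi^*\notin H^1$, then $\|\psi_x(t)\|_{L^2}^2\sim \log|\log(T-t)|/(\pi(T-t))$, (3) if $\psi^*\in H^1$, then the width of the ground state divided by $T-t$ converges to $\sqrt{8(E(\psi)-E(\psi^*))}$, and (4) the log-log law in (2) holds on an open set of data that contains all data of negative energy. For the translation invariant $L^2$ critical equation, the corresponding theory of Merle \& Rapha\"el requires the mass to be close to that of the ground state.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the 1D nonlinear Schr\"odinger equation (NLS) with focusing cubic \emph{point nonlinearity}
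\begin{equation}\label{E:point}
i\partial_t\psi+\partial_x^2\psi+\delta|\psi|^2\psi=0 ,
\end{equation}
in which $\delta$ is the Dirac mass at $x=0$. A solution is a free wave on each half-line, and $\partial_x\psi$ jumps by $-|\psi(0,t)|^2\psi(0,t)$ across the origin. The scaling $\psi\mapsto\lambda^{1/2}\psi(\lambda x,\lambda^2t)$ preserves both the equation and the $L^2$ norm, so \eqref{E:point} should be compared with the standard $L^2$ critical NLS
\begin{equation}\label{E:standard}
i\partial_t\psi+\Delta\psi+|\psi|^{4/d}\psi=0,\qquad x\in\R^d .
\end{equation}

We recall the basic theory of \eqref{E:point} from Adami \& Teta \cite{AT} and Holmer \& Liu \cite{HL1}. Each $\psi_0\in H^1(\R)$ generates a maximal solution $\psi\in C([0,T);H^1)$, which depends continuously on $\psi_0$ on compact time intervals. The mass and energy
$$M(\psi)=\|\psi\|_{L^2}^2,\qquad E(\psi)=\tfrac12\|\psi_x\|_{L^2}^2-\tfrac14|\psi(0,t)|^4$$
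are conserved. If $T<\infty$, then $\|\psi_x(t)\|_{L^2}\to\infty$ as $t\nearrow T$, and $\psi$ is said to \emph{blow up}. This happens whenever $E(\psi)<0$ \cite[Theorem 1.5]{HL1}. The \emph{ground state}
$$\varphi_0(x)=\sqrt2\,e^{-|x|},\qquad M(\varphi_0)=2,\qquad E(\varphi_0)=0,$$
gives the solitary wave $e^{it}\varphi_0$. Whenever $\psi(0,t)\ne0$, we define a scale and a phase by
$$\rho(t)=\frac{2}{|\psi(0,t)|^2},\qquad \theta(t)=\arg\psi(0,t).$$
Conservation of energy reads
\begin{equation}\label{E:rho}
\|\psi_x(t)\|_{L^2}^2=2\rho(t)^{-2}+2E(\psi),
\end{equation}
so $\rho(t)\to0$ at blow-up.

For \eqref{E:standard}, blow-up is well understood when the mass is slightly above that of the ground state. In that range Merle \& Rapha\"el \cite{MR3,MR5} proved that a blow-up solution is the sum of one concentrating ground state and a remainder that converges in $L^2$. (Their theory uses a spectral property, which is proved for $d=1$ and has been checked numerically in other low dimensions.) For large mass, the recent preprint of Zhang \cite{Zh} shows that the mass concentrates at finitely many points, each carrying at least the ground state mass, but does not identify the profiles or the masses. For \eqref{E:point}, Holmer \& Liu \cite[Theorems 1.6, 1.8]{HL1} proved that at least mass $2$ concentrates, and that if the mass is close to $2$, then the rescaled solution eventually stays near $\varphi_0$. Our first theorem identifies the profile and the concentrated mass for all data.

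\begin{theorem}[universal profile and exact mass quantization]\label{T:profile}
Suppose that $\psi$ is any $H^1$ solution of \eqref{E:point} with $T<\infty$. Then there is $\psi^*\in L^2$ such that, as $t\nearrow T$,
\begin{align}
\psi(x,t)-e^{i\theta(t)}\rho(t)^{-1/2}\varphi_0\big(x/\rho(t)\big)&\to\psi^*(x)&&\text{in }L^2,\label{E:main1}\\
e^{-i\theta(t)}\rho(t)^{1/2}\psi(\rho(t)x,t)&\to\varphi_0(x)&&\text{in }\dot H^1\cap L^\infty.\label{E:main2}
\end{align}
In particular, $|\psi(t)|^2\rightharpoonup2\delta+|\psi^*|^2$ as measures.
\end{theorem}

The proof is completed in \S\ref{S:proofs}. The same statement is false for \eqref{E:standard} with $d=2$, where Martel \& Rapha\"el \cite{MaR} constructed solutions in which several ground states collapse at one point.

We turn to the blow-up rate. For \eqref{E:standard}, the log-log law was predicted by Fraiman \cite{Fr} and by Landman, Papanicolaou, Sulem, \& Sulem \cite{LPSS}, and Perelman \cite{Pe} first constructed solutions obeying it. Merle \& Rapha\"el \cite{MR1,MR2,MR4} and Rapha\"el \cite{Ra} proved that, near the ground state mass, either this law holds or $\|\nabla\psi(t)\|_{L^2}\gtrsim(T-t)^{-1}$. The solutions of Bourgain \& Wang \cite{BW} are of the second kind. For large mass, Kwak \& Kwon \cite{KwK} recently excluded the self-similar rate, and proved a one-sided, time-averaged log-log bound for radial solutions with $d\ge2$. For \eqref{E:point} we have the following.

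\begin{theorem}[classification of blow-up rates]\label{T:rates}
In the setting of Theorem \ref{T:profile}, exactly one of the following holds.
\begin{enumerate}
\item (Log-log blow-up.) $\psi^*\notin H^1$, and
\begin{gather}
\lim_{t\nearrow T}\ \rho(t)^2\,\frac{\log|\log(T-t)|}{T-t}=2\pi,\label{E:loglog}\\
\lim_{R\searrow0}\ (\log|\log R|)^2\int_{|x|\le R}|\psi^*|^2\,dx=\frac{\pi^2}4 .\label{E:singular}
\end{gather}
\item (Pseudoconformal or faster blow-up.) $\psi^*\in H^1$, $\psi^*(0)=0$, $E(\psi)>0$, $E(\psi)\ge E(\psi^*)$, and
\begin{equation}\label{E:conformal}
\lim_{t\nearrow T}\frac{\rho(t)}{T-t}=\sqrt{8\big(E(\psi)-E(\psi^*)\big)} .
\end{equation}
\end{enumerate}
\end{theorem}

The two cases are treated in \S\ref{S:loglog} and \S\ref{S:conformal}. Case (2) occurs, with $\psi^*=0$, for the minimal mass solutions of \cite{HL1}. We note that the counterparts of \eqref{E:singular} and \eqref{E:conformal} in \cite{MR5,Ra} are inequalities, whereas here they are limits.

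Near the ground state mass, log-log blow-up for \eqref{E:standard} is stable and occurs for all data of negative energy \cite{MR4,Ra}. For \eqref{E:point} the mass is again unrestricted.

\begin{theorem}[stability of log-log blow-up]\label{T:stable}
The set of $\psi_0\in H^1$ for which $T<\infty$ and \eqref{E:loglog} holds is open in $H^1$, and $T$ is continuous on it. It contains every $\psi_0$ with $E(\psi_0)<0$.
\end{theorem}

The proof is in \S\ref{S:proofs}. We do not decide whether the limit in \eqref{E:conformal} can vanish, or whether case (2) is always unstable.

Three facts replace the smallness of the excess mass. First, the total radiated mass is finite, and this limits the low frequencies of $(T-t)^{1/4}\psi(0,t)$ in the variable $-\log(T-t)$ (Lemma \ref{L:radiation}). That bound excludes the self-similar rate and gives one half of \eqref{E:loglog}. The observation that this half of the log-log law has a linear origin is due to Kwak \& Kwon \cite{KwK} for \eqref{E:standard}. Second, a suitable limit of rescaled solutions does not radiate, and complex analysis shows that it is the solitary wave (Prop.~\ref{P:liouville}). The idea of confining the time spectrum of a limiting trajectory comes from the work of Komech \& Komech \cite{KK} on the Klein-Gordon equation. Their use of the Titchmarsh theorem needs a bounded spectral gap, which we do not have. Third, the part of the solution outside the ground state, however large its mass, can be compared with a free wave that vanishes at the origin (Lemma \ref{L:comparison}).

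The local analysis in \S\ref{S:modulation} follows Merle \& Rapha\"el \cite{MR1,MR2}, to whom the almost self-similar profiles, the orthogonality conditions, and the virial inequality for the parameter $b$ are due. The comparison of $b$ with the scale in \S\ref{S:convergence} follows Rapha\"el \cite{Ra}. We prove all of these statements for \eqref{E:point}, including the spectral property.

Constructions of log-log and Bourgain-Wang solutions of \eqref{E:point} with mass near $2$ were announced in \cite{HL1}; we are not aware that they have appeared. For supercritical point nonlinearities, see Holmer \& Liu \cite{HL2} on self-similar profiles and Adami, Fukuizumi, \& Holmer \cite{AFH} on scattering. The defocusing cubic case is treated by Harrop-Griffiths, Killip, \& Vi\c{s}an \cite{HKV}, and Tentarelli \cite{Te} gives a survey. Decompositions of large blow-up solutions are known for two other $L^2$ critical models, the equivariant self-dual Chern-Simons-Schr\"odinger equation (Kim, Kwon, \& Oh \cite{KKO}) and the Calogero-Moser derivative NLS (Kim \& Kwon \cite{KiK}). Both have nonnegative energy, in contrast to \eqref{E:point}.

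\section{Linear identities and the radiation bound}\label{S:linear}

We write $\|\cdot\|$ for the norm of $L^2(\R)$, $(f,g)=\Re\int f\bar g$, and $\hat f(k)=\int e^{-ikx}f(x)\,dx$. The notation $f\sim g$ means $f/g\to1$.

The odd part $\psi_o$ of a solution is a free wave in $C(\R;H^1)$ that vanishes at $x=0$. The even part $\psi_e$ solves \eqref{E:point}, and $E(\psi)=E(\psi_e)+\frac12\|\partial_x\psi_o\|^2$. All three theorems therefore reduce to the even case. They are also invariant under scaling. \emph{From now on, solutions are even and $E=E(\psi)$ satisfies $|E|<1$.}

Put $q(t)=\psi(0,t)$ and $F=|q|^2q$. When $q(t)\neq0$, put
$$B=q\,e^{-|x|/\rho}=e^{i\theta}\rho^{-1/2}\varphi_0(x/\rho),\qquad r=\psi-B,\qquad D=\rho\|r_x\| .$$
Thus $r(0,t)=0$, and $D$ is the $\dot H^1$ distance between the two sides of \eqref{E:main2}. If $f\in H^1$ and $f(0)=0$, then $(B,f)=-\rho^2(B_x,f_x)$. Since $E(B)=0$, this gives
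\begin{equation}\label{E:Br}
|(B,f)|\le\sqrt2\,\rho\|f_x\|,\qquad 2(B,r)=D^2-2\rho^2E .
\end{equation}

Let $\zeta(x,t)$ be smooth and rapidly decreasing in $x\ge0$. Testing \eqref{E:point} with $\zeta(|x|,t)$ gives
\begin{equation}\label{E:green}
\frac d{dt}\int_0^\infty\psi\zeta\,dx=\int_0^\infty\psi\,(\zeta_t+i\zeta_{xx})\,dx+iq\,\zeta_x(0,t)+\frac i2F\,\zeta(0,t).
\end{equation}
In particular, the odd function $\Psi=(\sgn x)\psi$ solves $i\Psi_t+\Psi_{xx}=2q\delta'$. Taking Fourier transforms in $x$,
\begin{equation}\label{E:duhamel}
\partial_t\big(e^{ik^2t}\hat\psi\big)=iFe^{ik^2t},\qquad \partial_t\big(e^{ik^2t}\hat\Psi\big)=2kq\,e^{ik^2t}.
\end{equation}
These identities hold for any even distributional solution in $L^\infty_tH^1$. Such a solution lies in $W^{1,\infty}_tH^{-1}$, so it also conserves mass, and \eqref{E:weak}, \eqref{E:holder} below apply to it.

\begin{lemma}\label{L:elementary}
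Let $J=[t_1,t_2]$ lie in the interval of existence, $\chi\in C^1(J)$, and $L>0$. Then
\begin{gather}
\Big|\int_JF\chi\Big|+\frac1L\Big|\int_Jq\chi\Big|\le C\|\psi\|\Big(L^{1/2}\big(\|\chi\|_{L^\infty}+\|\chi'\|_{L^1}\big)+L^{-3/2}\|\chi\|_{L^1}\Big),\label{E:weak}\\
|q(t_2)-q(t_1)|\le C|J|^{1/4}\sup_J\|\psi_x\| .\label{E:holder}
\end{gather}
If $T<\infty$, then $\psi(t)$ has a weak limit $\psi^*$ in $L^2$ as $t\nearrow T$, and $(T-t)^{1/4}|q(t)|\ge c>0$ for $t$ near $T$.
\end{lemma}

\begin{proof}
For \eqref{E:weak}, take $\zeta=\chi(t)\phi(x/L)$ in \eqref{E:green}, first with $\phi=e^{-x^2}$ and then with $\phi=xe^{-x^2}$. For \eqref{E:holder}, let $\phi\in C_c^\infty(0,1)$ have integral $1$ and put $q_L=L^{-1}\int\psi\,\phi(x/L)\,dx$. Then $|q-q_L|\le CL^{1/2}\|\psi_x\|$ and $|q_L'|\le CL^{-3/2}\|\psi_x\|$, and we take $L=|J|^{1/2}$.

The weak limit exists because $\int\psi\phi\,dx$ is Lipschitz in $t$ for each $\phi\in C_c^\infty(\R\setminus\{0\})$. Finally, apply \eqref{E:holder} between $t$ and the first later time at which $|q|$ has doubled. By \eqref{E:rho}, this gives $|q(t)|\le C(T-t)^{1/4}|q(t)|^2$ for $t$ near $T$.
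\end{proof}

When $T<\infty$, we use the self-similar variables
$$\tau=-\log(T-t),\qquad w(\tau)=(T-t)^{1/4}q(t),$$
and set $w=0$ for $\tau<-\log T$.

\begin{lemma}[radiation bound]\label{L:radiation}
Let $w^{\tau_1}=w\mathbf 1_{\tau\le\tau_1}$. For all $\tau_1$ and all $\Omega\ge0$,
$$\int_{-\infty}^\Omega|\widehat{w^{\tau_1}}(\xi)|^2\,d\xi\le CM(\psi)\,e^{2\pi\Omega}.$$
\end{lemma}

\begin{proof}
Let $t_1\ge 0$ correspond to $\tau_1$ and put $G(\sigma)=\int_{T-t_1}^Tq(T-u)e^{-i\sigma u}\,du$. Integrate the second identity in \eqref{E:duhamel} over $[0,t_1]$, apply Plancherel's theorem, and substitute $\sigma=k^2$. This gives
$$\int_0^\infty|\sigma^{3/4}G(\sigma)|^2\,\frac{d\sigma}\sigma\le CM(\psi).$$
For $h>0$,
$$\int_0^\infty\sigma^{\frac34-i\xi}e^{-h\sigma}G(\sigma)\frac{d\sigma}\sigma=\Gamma(\tfrac34-i\xi)\int_{T-t_1}^Tq(T-u)(h+iu)^{-\frac34+i\xi}\,du .$$
As $h\searrow0$, the right side tends to $\Gamma(\frac34-i\xi)e^{-3\pi i/8}e^{-\pi\xi/2}\,\widehat{w^{\tau_1}}(\xi)$. By Plancherel's theorem in the variable $\log\sigma$ and Fatou's lemma,
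$$\int_\R|\Gamma(\tfrac34-i\xi)|^2e^{-\pi\xi}\,|\widehat{w^{\tau_1}}(\xi)|^2\,d\xi\le CM(\psi).$$
Stirling's formula gives $|\Gamma(\frac34-i\xi)|^2\ge ce^{-\pi|\xi|}$, and the lemma follows.
\end{proof}

A \emph{Dirichlet wave} is a function $z=(\sgn x)Z$, where $Z$ is an odd $H^1$ solution of $iZ_t+Z_{xx}=0$. It belongs to $C(\R;H^1)$, it vanishes at $x=0$, and $\|z\|$, $\|z_x\|$ are constant. Any even $H^1$ function vanishing at $0$ can be prescribed as its value at a given time.

\begin{lemma}[comparison with a Dirichlet wave]\label{L:comparison}
If $z$ is a Dirichlet wave and $t_1\le t$, then
\begin{equation}\label{E:comp1}
\Big|\,\|\psi(t)-z(t)\|^2-\|\psi(t_1)-z(t_1)\|^2\Big|\le C\|z_x\|\,\|q\|_{L^{4/3}(t_1,t)} .
\end{equation}
If $q(t_1)$ and $q(t)$ are nonzero and $z(t_1)=r(t_1)$, then
\begin{equation}\label{E:comp2}
D(t)^2+\|r(t)-z(t)\|^2\le2\rho(t)^2+C\,\frac{D(t_1)}{\rho(t_1)}\Big(\rho(t)+\|q\|_{L^{4/3}(t_1,t)}\Big).
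\end{equation}
The constants are absolute. In particular, they do not depend on the mass.
\end{lemma}

\begin{proof}
For \eqref{E:comp1}, we may assume by density that $Z$ is a Schwartz function of $x$. By \eqref{E:green}, $\frac d{dt}\int\psi\bar z=2iq\,\overline{Z_x(0,t)}$. Now use H\"older's inequality, the Strichartz estimate $\|Z_x\|_{L^4_tL^\infty_x}\le C\|z_x\|$, and the conservation of $\|\psi\|$ and $\|z\|$.

If $z(t_1)=r(t_1)$, then $\|\psi(t_1)-z(t_1)\|^2=2$. At time $t$, by \eqref{E:Br},
$$\|\psi-z\|^2=2+D^2-2\rho^2E-2(B,z)+\|r-z\|^2,\qquad|(B,z)|\le\sqrt2\,\rho\|z_x\| .$$
Since $\|z_x\|=D(t_1)/\rho(t_1)$, \eqref{E:comp2} follows from \eqref{E:comp1}.
\end{proof}

\section{A Liouville theorem and its application}\label{S:liouville}

In this section, we show that every blow-up solution approaches the ground state along some sequence of times.

\begin{proposition}[Liouville theorem]\label{P:liouville}
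Let $U\in L^\infty(\R;H^1)$ be an even solution of \eqref{E:point}, and put $q=U(0,\cdot)$, $F=|q|^2q$. Suppose that $q$ never vanishes, that $q(0)=\sqrt2$, and that the distributions $\hat q$ and $\hat F$ vanish on $(-\infty,0)$. Then $U=e^{it}\varphi_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: an integral formula.} The functions $q$ and $F$ are bounded and continuous, with spectrum in $[0,\infty)$. Their Poisson extensions to $\C_+=\{\Im z>0\}$, denoted by the same letters, are therefore bounded, holomorphic, and continuous up to $\R$. Apply \eqref{E:weak} on intervals increasing to $\R$, with $\chi$ the Poisson kernel at height $y$ and $L=y^{1/2}$. We get $|F(iy)|\le Cy^{-3/4}$.

For $g\in C_c^\infty(0,\infty)$, take $\zeta=\int g(\xi)e^{-i\xi t-\sqrt\xi x}\,d\xi$ in \eqref{E:green} and integrate over $t\in\R$. Since $\zeta_t+i\zeta_{xx}=0$, we obtain
\begin{equation}\label{E:symbol}
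\hat F=2\sqrt\xi\,\hat q\quad\text{on }(0,\infty).
\end{equation}
We claim that
\begin{equation}\label{E:abel}
F(z)=-\frac{2i}{\sqrt\pi}\int_0^\infty q'(z+iy)\,\frac{dy}{\sqrt y},\qquad z\in\C_+ .
\end{equation}
Because $|q'(z)|\le C/\Im z$, the right side is holomorphic and $O((\Im z)^{-1/2})$. On the line $\Im z=h$, its Fourier transform vanishes for $\xi<0$ and equals $2\sqrt\xi e^{-h\xi}\hat q$ for $\xi>0$, by Fubini's theorem. Hence the difference of the two sides is bounded on this line with spectrum in $\{0\}$. It is thus constant on the line, and so in $\C_+$. It tends to $0$ at $i\infty$, which proves \eqref{E:abel}.

\emph{Step 2: $q$ is entire.} For $\Im z<0$, define $q(z)=\overline{F(\bar z)/q(\bar z)^2}$. On $\R$ we have $q\ne0$ and $F/q^2=\bar q$. By Morera's theorem, $q$ is now meromorphic in $\C$, with poles only in $\Im z<0$. With $q^\sharp(z)=\overline{q(\bar z)}$, the formula $F=q^2q^\sharp$ extends $F$ meromorphically as well.

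Let $\mathcal O$ be the set of $z$ such that the ray $z+i[0,\infty)$ contains no pole of $q$. It is open and connected, and \eqref{E:abel} persists on $\mathcal O$ by analytic continuation. Suppose that $q$ has a pole. Choose a pole $z_0$ which is the highest one on its vertical line, and let $m\ge1$ be its order. Then $q'(z_0+iy)\sim c\,y^{-m-1}$ as $y\searrow0$, with $c\ne0$. By \eqref{E:abel},
$$F(z_0+ih)\sim-\frac{2ic}{\sqrt\pi}\,h^{-m-\frac12}\int_0^\infty(1+y)^{-m-1}\frac{dy}{\sqrt y}\qquad\text{as }h\searrow0 .$$
A meromorphic function cannot grow at a half-integer rate. Hence $q$ is entire.

\emph{Step 3: $|q|$ is constant.} We use the canonical factorization in $H^\infty(\C_+)$ \cite[Ch.~II]{Ga}. As $q$ is holomorphic across $\R$, it reads $q=e^{i\xi_0z}\mathcal B\,O$, where $\xi_0\ge0$, $\mathcal B$ is a Blaschke product, and $O$ is outer. If $\xi_0>0$, then $|q'(z)|\le Ce^{-\xi_0\Im z}$ for $\Im z\ge1$, and \eqref{E:abel} gives the same bound for $F$. So in all cases $e^{-i\xi_0z}F\in H^\infty(\C_+)$.

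The function $V=qq^\sharp$ is entire and $F=Vq$, so $F$ vanishes at the zeros of $\mathcal B$, counted with multiplicity. Hence $VO=e^{-i\xi_0z}F/\mathcal B\in H^\infty(\C_+)$. Since $O$ is outer and $V=|q|^2$ is bounded on $\R$, it follows that $V$ is bounded in $\C_+$. Since $V=V^\sharp$, it is bounded in $\C$, and so $V\equiv2$.

Now $F=2q$, and \eqref{E:symbol} shows that $\hat q$ is supported in $\{0,1\}$. As $q$ is bounded and $F(iy)\to0$, we get $q=\sqrt2e^{it}$. Thus $u=U-e^{it}\varphi_0$ is an even free $H^1$ wave with $u(0,t)=0$. This says that $\int_0^\infty e^{-ik^2t}\hat u(k,0)\,dk=0$ for all $t$, and hence $u=0$.
\end{proof}

\begin{proposition}\label{P:sequence}
If $T<\infty$, then $D(t_n)\to0$ for some sequence $t_n\to T$.
\end{proposition}

\begin{proof}
We first show that $w$ is unbounded. If it were bounded, then \eqref{E:rho} and \eqref{E:holder} would make it uniformly continuous on $[-\log T,\infty)$. By Lemma \ref{L:elementary}, $|w|\ge c$ for large $\tau$. We could then choose a Schwartz approximate identity $\phi$, with $\hat\phi$ compactly supported, such that $|\phi*w|\ge c/2$ for large $\tau$. But Lemma \ref{L:radiation} bounds $\phi*w^{\tau_1}$ in $L^2$ uniformly in $\tau_1$, so $\phi*w\in L^2$ by Fatou's lemma. This is a contradiction.

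Take $T_n\nearrow T$, let $t_n$ maximize $(T_n-t)|q(t)|^4$ on $[0,T_n]$, and put $\rho_n=\rho(t_n)$. The maxima tend to infinity, so $t_n\to T$ and $(T_n-t_n)/\rho_n^2\to\infty$. Also $|q(t)|^4\le2|q(t_n)|^4$ for $0\le t\le\frac12(t_n+T_n)$. The solutions
$$\psi_n(x,t)=e^{-i\theta(t_n)}\rho_n^{1/2}\psi(\rho_nx,t_n+\rho_n^2t)$$
are defined on $[T_n^-,T_n^+)$, where $T_n^-=-t_n/\rho_n^2$ and $T_n^+=(T-t_n)/\rho_n^2$. By \eqref{E:rho}, they are uniformly bounded in $L^\infty_t H^1\cap W^{1,\infty}_tH^{-1}$ on intervals exhausting $\R$. Along a subsequence, $\psi_n(t)\rightharpoonup U(t)$ in $H^1$ for each $t$, and by \eqref{E:holder} the traces $q_n$ converge locally uniformly to the trace $q_U$. So $U\in L^\infty(\R;H^1)$ solves \eqref{E:point} and $q_U(0)=\sqrt2$. Since $E(\psi_n)=\rho_n^2E\to0$, we have $E(U(t))\le0$ for all $t$. The mass of $U$ is a positive constant, so this forces $q_U(t)\ne0$ for all $t$.

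It remains to check the spectral hypothesis. Let $g\in C_c^\infty(0,\infty)$. Then $\chi(t)=\int g(k)e^{ik^2t}\,dk$ is a Schwartz function. Integrate the identities \eqref{E:duhamel} for $\psi_n$ against $g(k)$ and $g(k)/k$ respectively, and use $\psi(t)\rightharpoonup\psi^*$. With $F_n=|q_n|^2q_n$, this gives
$$\limsup_{t\nearrow T_n^+}\Big(\Big|\int_{T_n^-}^tF_n\chi\Big|+\Big|\int_{T_n^-}^tq_n\chi\Big|\Big)\le C_g\sum_f\|\hat f\|_{L^2(|k|\ge c_g/\rho_n)},$$
where $f$ runs over $\psi_0$, $\psi^*$, $(\sgn x)\psi_0$, $(\sgn x)\psi^*$. The right side tends to $0$ as $n\to\infty$. Let $\phi\in C_c^\infty(\R)$ equal $1$ near $0$. By \eqref{E:weak} with $L=1$, replacing $\chi$ by $\chi(t)\phi(t/R)$ changes the integrals by an amount that tends to $0$ as $R\to\infty$, uniformly in $n$ and $t$. Sending $n\to\infty$ and then $R\to\infty$, we find $\int q_U\chi=\int|q_U|^2q_U\chi=0$. As $g$ is arbitrary, both Fourier transforms vanish on $(-\infty,0)$.

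By Prop.~\ref{P:liouville}, $\psi_n(0)\rightharpoonup\varphi_0$ in $H^1$. By \eqref{E:rho}, $\|\partial_x\psi_n(0)\|^2\to2=\|\varphi_0'\|^2$. Hence $D(t_n)=\|\partial_x(\psi_n(0)-\varphi_0)\|\to0$.
\end{proof}

\section{Modulation near the ground state}\label{S:modulation}

In this section, we adapt the virial inequality of Merle \& Rapha\"el \cite{MR1,MR2} to \eqref{E:point}. The remainder is not assumed to be small in $L^2$. Fix $\mu\in(0,\pi)$. Here and in \S\ref{S:convergence}, constants depend only on $\mu$.

Let $X$ be the space of even functions whose restriction to $[0,\infty)$ is smooth with all derivatives rapidly decreasing. Let $\cH$ be the space of even functions for which
$$\|f\|_\cH^2=\|f'\|^2+|f(0)|^2$$
is finite. Since $|f(y)|\le(1+|y|)^{1/2}\|f\|_\cH$, pairing with an element of $X$ is continuous on $\cH$. Define
$$\Lambda=\tfrac12+y\partial_y,\qquad \cN_b(f)=f''-f+ib\Lambda f+\delta|f|^2f .$$
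The operator $\Lambda$ is antisymmetric and maps $X$ to $X$. Integration by parts gives
\begin{equation}\label{E:pohozaev}
(\cN_b(f),\Lambda f)=-2E(f),\qquad f\in X .
\end{equation}
By direct computation,
\begin{equation}\label{E:products}
\begin{gathered}
(\varphi_0,\Lambda\varphi_0)=0,\qquad\|\Lambda\varphi_0\|^2=-(\varphi_0,\Lambda^2\varphi_0)=\tfrac12,\\
\|y\varphi_0\|^2=-(y^2\varphi_0,\Lambda\varphi_0)=1 .
\end{gathered}
\end{equation}

\begin{lemma}[almost self-similar profiles]\label{L:profiles}
For small $|b|$ there is a smooth family $Q_b\in X$ with $Q_0=\varphi_0$, $\partial_bQ_b|_{b=0}=-\frac i4y^2\varphi_0$, and $Q_{-b}=\overline{Q_b}$, such that $\cR_b=\cN_b(Q_b)$ is $O(e^{-\mu/(2|b|)})$ in every seminorm of $X$. Moreover,
\begin{equation}\label{E:massQ}
E(Q_b)=O(e^{-\mu/(2|b|)}),\qquad M(Q_b)=2+\tfrac14b^2+O(b^4).
\end{equation}
\end{lemma}

\begin{proof}
Since $\int_0^2\sqrt{1-u^2/4}\,du=\pi/2$, there is $\nu\in(0,1)$ with
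$$(1-\nu)\int_0^{2-\nu}\sqrt{1-u^2/4}\,du>\mu/2 .$$
Let $\kappa(u)$ be smooth, even, and positive, equal to $\sqrt{1-u^2/4}$ for $|u|\le2-\nu$, and constant for $|u|\ge2$. By the maximum principle, the Green's function of $-\partial_y^2+\kappa(by)^2$ is positive and at most $Ce^{-c|y-y'|}$. Using the differential equation to estimate derivatives, we see that the inverse of this operator is bounded on $X$, uniformly for $|b|\le1$. By the resolvent identity, the decaying solution $G_b$ of $-G_b''+\kappa(by)^2G_b=\delta$ is a smooth even function of $b$ with values in $X$, and $G_0=\frac12e^{-|y|}$. Put
$$P_b=G_b(0)^{-3/2}G_b,\qquad Q_b=e^{-iby^2/4}P_b .$$
Then $P_b=\varphi_0+O(b^2)$ in $X$, and $P_b''-\kappa(by)^2P_b+\delta P_b^3=0$. Hence
$$\cR_b=\big(\kappa(by)^2-1+\tfrac14b^2y^2\big)Q_b,$$
which is supported in $|by|\ge2-\nu$. For small $|b|$, the function
$$P_b(0)\exp\Big(-(1-\nu)\int_0^y\kappa(by')\,dy'\Big)$$
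is a supersolution for $-\partial_y^2+\kappa(by)^2$ on $y>0$, so it bounds $P_b$ there. By the differential equation, it also bounds each derivative of $P_b$ up to a constant. The estimate on $\cR_b$ follows from the choice of $\nu$, and the estimate on $E(Q_b)$ then follows from \eqref{E:pohozaev}.

Finally, $\varphi_0$ is a critical point of $2E+M$, so $2E(P_b)+M(P_b)=2+O(b^4)$. Since $E(Q_b)=E(P_b)+\frac18b^2\|yP_b\|^2$ and $\|yP_b\|^2=1+O(b^2)$, the expansion of the mass follows.
\end{proof}

Let $\eta>0$ be a small constant, which we may decrease finitely many times. We say that $\psi(t)$ is \emph{in the tube} if $q(t)\ne0$, $D(t)\le\eta$, and $\rho(t)\le\eta$.

\begin{lemma}[decomposition]\label{L:decomposition}
While $\psi(t)$ is in the tube, there are $C^1$ functions $\lambda(t)$, $\gamma(t)$, $b(t)$ such that
\begin{gather}
\psi(x,t)=e^{i\gamma}\lambda^{-1/2}v(x/\lambda,t),\qquad v=Q_b+\epsilon,\notag\\
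(\epsilon,\Lambda Q_b)=(\epsilon,i\Lambda Q_b)=(\epsilon,i\Lambda^2Q_b)=0,\label{E:orth}\\
|\lambda/\rho-1|\le CD,\qquad C^{-1}D\le|b|+\|\epsilon\|_\cH\le CD .\label{E:size}
\end{gather}
The parameters $\lambda$, $e^{i\gamma}$, $b$ depend continuously on $\psi(t)\in H^1$. Conjugating $\psi(t)$ preserves $\lambda$ and changes the sign of $b$.
\end{lemma}

\begin{proof}
At a given time, we may rescale and rotate so that $\rho=1$ and $\theta=0$. Then $\|\psi-\varphi_0\|_\cH=D$. After moving the scaling onto the test functions, the three expressions in \eqref{E:orth} are smooth functions of $\psi\in\cH$ and $(\lambda,\gamma,b)$. At $\psi=\varphi_0$ and $(\lambda,\gamma,b)=(1,0,0)$, the derivatives of $\epsilon$ in the parameters are $\Lambda\varphi_0$, $-i\varphi_0$, and $\frac i4y^2\varphi_0$. The Jacobian is invertible by \eqref{E:products}. The implicit function theorem gives locally unique parameters within $O(D)$ of $(1,0,0)$, and hence $\|\epsilon\|_\cH\le CD$. Conversely, $D$ is invariant under scaling and rotation, and computing it for $v$ gives $D\le C\|v-\varphi_0\|_\cH\le C(|b|+\|\epsilon\|_\cH)$. The parameters are $C^1$ in time because $\psi\in C^1_tH^{-1}$ and $X\subset H^1$. The last assertion follows from uniqueness.
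\end{proof}

We introduce the rescaled time $s$ by $ds/dt=\lambda^{-2}$.

\begin{lemma}[modulation inequalities]\label{L:virial}
While $\psi(t)$ is in the tube,
\begin{gather}
|\lambda_s/\lambda|+|\gamma_s-1|\le CD,\label{E:rough}\\
b_s\ge c\|\epsilon\|_\cH^2-C\lambda^2-Ce^{-\mu/|b|} .\label{E:virial}
\end{gather}
Moreover, there are $C^1$ functions $\ell_\pm=\rho\,(1+O(D))$ such that
\begin{equation}\label{E:ell}
(\log\ell_-)_s\le-b+C(b^2+\lambda^2),\qquad(\log\ell_+)_s\ge-b-C(b^2+\lambda^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $\alpha=\lambda_s/\lambda+b$ and $\beta=\gamma_s-1$. When paired with elements of $X$, \eqref{E:point} becomes
\begin{equation}\label{E:v}
iv_s+\cN_b(v)=\beta v+i\alpha\Lambda v .
\end{equation}
Let $f_b$ be one of $\Lambda Q_b$, $i\Lambda Q_b$, $\Lambda^2Q_b$. By \eqref{E:orth},
\begin{equation}\label{E:vs}
(iv_s,f_b)=b_s\big[(i\partial_bQ_b,f_b)-(i\epsilon,\partial_bf_b)\big].
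\end{equation}
Pairing \eqref{E:v} with these three functions gives a linear system for $(\alpha,\beta,b_s)$. Its matrix is within $O(D)$ of an invertible one by \eqref{E:products}, and $(\cN_b(v),f_b)=O(D)$. So $|\alpha|+|\beta|\le CD$, which proves \eqref{E:rough}.

For $f_b=\Lambda Q_b$, the right side of \eqref{E:v} contributes nothing, by \eqref{E:orth} and the antisymmetry of $\Lambda$. The bracket in \eqref{E:vs} is $-\frac14+O(D)$. Therefore
$$\big(\tfrac14+O(D)\big)\,b_s=(\cN_b(v),\Lambda Q_b).$$
If $\epsilon\in X$, then by \eqref{E:pohozaev} the right side equals $-2E(v)-(\cN_b(v),\Lambda\epsilon)$. Expanding,
$$(\cN_b(v),\Lambda Q_b)=-2E(v)+(\Lambda\cR_b,\epsilon)+\|\epsilon'\|^2-\tfrac12\Re\big[(|v|^2v-|Q_b|^2Q_b)\bar\epsilon\,\big]_{y=0}.$$
This identity extends by density to all even $\epsilon\in H^1$. Since $E(v)=\lambda^2E$ and $Q_b(0)=\sqrt2+O(b^2)$, we obtain
\begin{equation}\label{E:bs}
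\big(\tfrac14+O(D)\big)\,b_s=H(\epsilon)+O\big(D\|\epsilon\|_\cH^2+\lambda^2+e^{-\mu/(2|b|)}\|\epsilon\|_\cH\big),
\end{equation}
where
$$H(\epsilon)=\|\epsilon'\|^2-3(\Re\epsilon(0))^2-(\Im\epsilon(0))^2 .$$

We now prove that $H$ is coercive, which is the spectral property for \eqref{E:point}. Put $\mathcal E=D\|\epsilon\|_\cH+\lambda^2+e^{-\mu/(2|b|)}$. Expand $\lambda^2E=E(Q_b+\epsilon)$, using $E'(\varphi_0)=-\varphi_0$ and \eqref{E:massQ}. This gives $(\Re\epsilon,\varphi_0)=O(\mathcal E)$. By \eqref{E:orth}, $(\Im\epsilon,\Lambda\varphi_0)$ and $(\Im\epsilon,\Lambda^2\varphi_0)$ are also $O(\mathcal E)$. For real $f\in\cH$ and real $g\in X$ with $g(0)=1$, we have $f(0)=-\int_0^\infty(f'g+fg')\,dy$, and so
$$|f(0)|\le\Big(\frac12\int_0^\infty g^2\,dy\Big)^{1/2}\|f'\|+\Big|\int_0^\infty fg'\,dy\Big| .$$
For $f=\Re\epsilon$, take $g=e^{-y}$ on $y>0$. For $f=\Im\epsilon$, take $g=(1+3y-2y^2)e^{-y}$, for which
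$$g'=(2-7y+2y^2)e^{-y}=(3\Lambda+2\Lambda^2)e^{-y},\qquad\int_0^\infty g^2\,dy=\frac74 .$$
We obtain
$$|\Re\epsilon(0)|\le\tfrac12\|\Re\epsilon'\|+C\mathcal E,\qquad|\Im\epsilon(0)|\le\sqrt{\tfrac78}\,\|\Im\epsilon'\|+C\mathcal E .$$
Since $\frac34<1$ and $\frac78<1$, it follows that $H(\epsilon)\ge c\|\epsilon\|_\cH^2-C\mathcal E^2$. Inserting this in \eqref{E:bs} proves \eqref{E:virial}, for $\eta$ small.

Finally, pair \eqref{E:v} with $iy^2\varphi_0$. Since $(\partial_y^2-1)(y^2\varphi_0)=4\Lambda\varphi_0$, \eqref{E:orth} gives
$$(\cN_b(v),iy^2\varphi_0)=4(\Im\epsilon,\Lambda\varphi_0)+O(D^2)=O(D^2).$$
The right side of \eqref{E:v} contributes $-\alpha+O(D^2)$. So $\ell_0=\lambda\exp\big((v-\varphi_0,y^2\varphi_0)\big)$ satisfies
$$|(\log\ell_0)_s+b|\le C(b^2+\|\epsilon\|_\cH^2).$$
Put $\ell_\pm=\ell_0e^{\pm Ab}$. For a large enough constant $A$, \eqref{E:virial} yields \eqref{E:ell}.
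\end{proof}

\section{Convergence to the ground state}\label{S:convergence}

In this section, we upgrade Prop.~\ref{P:sequence} to convergence along all times. A subscript $1$ denotes the value at time $t_1$.

\begin{lemma}[persistence of focusing]\label{L:focusing}
There is $K>1$ such that the following holds for $\eta$ small. Suppose that $\psi$ is in the tube on $[t_1,t_2]$ and $b_1\ge K\rho_1$. Then on $[t_1,t_2]$,
\begin{equation}\label{E:foc1}
(\log\ell_-)_s\le-\tfrac12b,\qquad\rho\le2\rho_1,\qquad b\ge\tfrac12b_1(\rho/\rho_1)^{1/4}>0,
\end{equation}
and
\begin{equation}\label{E:foc2}
\int_{t_1}^{t_2}\frac{dt}\rho\le\frac{C\rho_1}{b_1},\qquad\|q\|_{L^{4/3}(t_1,t_2)}\le\frac{C\rho_1}{b_1^{3/4}},\qquad t_2-t_1\le\frac{C\rho_1^2}{b_1}.
\end{equation}
If $z$ is the Dirichlet wave with $z(t_1)=r(t_1)$, then on $[t_1,t_2]$,
\begin{equation}\label{E:foc3}
D^2+\|r-z\|^2\le CD_1b_1^{-3/4}.
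\end{equation}
\end{lemma}

\begin{proof}
Write $\ell=\ell_-$. For $\eta$ small, $b_1>\frac12K\ell_1$. Choose $K$ large and then $\eta$ small. As long as $b\ge\frac12K\ell$, \eqref{E:ell} and \eqref{E:virial} give
$$(\log\ell)_s\le-\tfrac12b,\qquad b_s\ge-\tfrac18b^2 .$$
Hence $\ell$ decreases and $b\ell^{-1/4}$ does not decrease. So $b/\ell$ increases, and the inequality $b\ge\frac12K\ell$ persists up to $t_2$. This proves \eqref{E:foc1}. For $1\le p\le2$, the substitution $u=\ell/\ell_1$ gives
$$\int_{s(t_1)}^{s(t_2)}(\ell/\ell_1)^p\,ds\le\frac2{b_1}\int_0^1u^{p-\frac54}\,du\le\frac C{b_1}.$$
The cases $p=1,\frac43,2$ are \eqref{E:foc2}. Finally, \eqref{E:foc3} follows from \eqref{E:comp2}, because $\rho_1\le b_1\le CD_1$.
\end{proof}

The symmetry $\psi(x,t)\mapsto\overline{\psi(x,-t)}$ changes the sign of $b$. So Lemma \ref{L:focusing} has the following backward form: if $\psi$ is in the tube on $[t',t]$, then
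\begin{equation}\label{E:backward}
b(t)\le-K\rho(t)\quad\Longrightarrow\quad b(t')<0\ \text{ and }\ \rho(t')\le2\rho(t).
\end{equation}

\begin{proposition}\label{P:convergence}
If $T<\infty$, then $D(t)\to0$ as $t\nearrow T$. Moreover, at least one of the following holds:
\begin{enumerate}
\item[(I)] for some $t_1<T$, $\psi$ is in the tube on $[t_1,T)$ and $b_1\ge K\rho_1$;
\item[(II)] $|b(t)|\le K\rho(t)$ for all $t$ near $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\limsup_{t\nearrow T}D(t)>\eta'$ for some $\eta'\in(0,\eta)$, and let $\sigma>0$ be small compared with $\eta'$. By Prop.~\ref{P:sequence}, and since $\rho\to0$, there are times $t_-<t_0<t_+<T$ such that
$$D(t_0)<\sigma,\qquad D(t_\pm)=\eta',\qquad D\le\eta'\ \text{ and }\ \rho\le\sigma^2\ \text{ on }[t_-,t_+].$$
The rest of the argument involves only this interval. Reversing time if necessary, we may assume $b(t_0)\ge0$. By \eqref{E:backward}, $b\ge-K\sigma^2$ on $[t_0,t_+]$.

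Let $t_1$ be the last time in $[t_0,t_+]$ at which $D=\sigma$. By \eqref{E:size}, there is a constant $c_0>0$ such that $|b|+\|\epsilon\|_\cH\ge2c_0\sigma$ on $[t_1,t_+]$. Let $t_2$ be the first time in $[t_1,t_+]$ at which $b\ge c_0\sigma$, or $t_2=t_+$ if there is none.

On $[t_1,t_2)$ we have $|b|\le c_0\sigma$ and $\|\epsilon\|_\cH\ge c_0\sigma$. By \eqref{E:virial}, $b_s\ge c\sigma^2$ there, so this interval has length at most $C/\sigma$ in the variable $s$. By \eqref{E:ell}, $(\log\ell_-)_s\le C\sigma^2$ on it, so $\rho\le C\rho_1$. As $|q|^{4/3}dt\le C\rho^{4/3}ds$, we get $\|q\|_{L^{4/3}(t_1,t_2)}\le C\rho_1\sigma^{-3/4}$.

If $t_2<t_+$, then Lemma \ref{L:focusing} applies on $[t_2,t_+]$, because $c_0\sigma\ge K\sigma^2$. In either case,
$$\rho(t_+)\le C\rho_1,\qquad\|q\|_{L^{4/3}(t_1,t_+)}\le C\rho_1\sigma^{-3/4}.$$
Now \eqref{E:comp2} gives $(\eta')^2=D(t_+)^2\le2\sigma^4+C\sigma^{1/4}$, which is false for small $\sigma$. Hence $D\to0$.

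Fix $t'$ such that $\psi$ is in the tube on $[t',T)$. Since $\rho\to0$, \eqref{E:backward} shows that $b>-K\rho$ near $T$. So if (I) fails, then (II) holds.
\end{proof}

\section{Log-log blow-up}\label{S:loglog}

In this section, $T<\infty$ and case (I) of Prop.~\ref{P:convergence} holds. Constants may now depend on $\psi$, and $o(1)$ refers to the limit $t\nearrow T$. We have $b>0$ and $b\to0$. Also $s\to\infty$, since $\lambda\to0$ while $\lambda_s/\lambda$ is bounded.

We first remove the term $\lambda^2$ from \eqref{E:virial}. By \eqref{E:foc1}, $\lambda^2\le Cb^8$. So $b_s\ge-Cb^8$, and hence $(b^{-6})_s\le Cb\le-C(\log\ell_-)_s$. Integrating, we get the first of the two bounds
\begin{equation}\label{E:virial2}
\lambda\le Ce^{-c/b^6},\qquad b_s\ge c\|\epsilon\|_\cH^2-Ce^{-\mu/b},
\end{equation}
and the second follows from it. In particular $b/\rho\to\infty$, so Lemma \ref{L:focusing} applies starting from any time near $T$.

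Call a time \emph{good} if $\|\epsilon\|_\cH\le b^{10}$. At a good time, $D\le Cb$. At a late time which is not good, $b_s>0$ by \eqref{E:virial2}. Since $b$ is positive and tends to $0$, there are arbitrarily late good times. Consequently, for every large $s$ there are good times $s_-\le s\le s_+$ such that
\begin{equation}\label{E:good}
b\text{ is nondecreasing on }[s_-,s_+],\qquad s_-\to\infty\text{ as }s\to\infty .
\end{equation}
(Take the nearest good times on each side, with $s_\pm=s$ if $s$ is good.)

\begin{lemma}\label{L:monotone}
We have $r(t)\to\psi^*$ in $L^2$, and
\begin{equation}\label{E:monotone}
\sup_{s'\ge s}b(s')\le(1+o(1))\,b(s).
\end{equation}
\end{lemma}

\begin{proof}
Let $t_1$ be a late good time. By \eqref{E:foc3}, $r$ stays within $Cb_1^{1/8}$ in $L^2$ of a Dirichlet wave on $[t_1,T)$. That wave converges in $L^2$ as $t\nearrow T$, and $b_1$ is arbitrarily small. So $r(t)$ is Cauchy in $L^2$. Its limit is $\psi^*$ because $B\rightharpoonup0$.

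Now let $z$ be the Dirichlet wave with
$$z(x,t_1)=e^{i\gamma_1}\lambda_1^{-1/2}\big[\epsilon(y,t_1)-\epsilon(0,t_1)e^{-|y|}\big]_{y=x/\lambda_1}.$$
By \eqref{E:comp1}, \eqref{E:foc2}, and \eqref{E:massQ},
\begin{equation}\label{E:core}
\|z_x\|\le Cb_1^{10}/\rho_1,\qquad\|\psi(t)-z(t)\|^2=2+\tfrac14b_1^2+O(b_1^4)\quad\text{for }t_1\le t<T .
\end{equation}
Let $t\ge t_1$ be another good time. Since $\rho\le2\rho_1$, the function $\tilde z=e^{-i\gamma}\lambda^{1/2}z(\lambda\,\cdot,t)$ satisfies $\|\tilde z\|_\cH\le Cb_1^{10}$. Hence
$$\|\psi(t)-z(t)\|^2=\|Q_b+\epsilon-\tilde z\|^2\ge M(Q_b)+2(Q_b,\epsilon-\tilde z)\ge2+\tfrac14b^2-Cb^4-Cb_1^{10}.$$
Comparing with \eqref{E:core} gives $b(s')\le(1+o(1))b(s)$ whenever $s\le s'$ are both good. For general $s\le s'$, \eqref{E:good} then gives
$$b(s')\le b(s'_+)\le(1+o(1))\,b(s_-)\le(1+o(1))\,b(s).\qedhere$$
\end{proof}

\begin{proposition}\label{P:loglog}
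The function $\omega=(T-t)/\lambda^2$ satisfies $2b\omega\to1$, and
\begin{equation}\label{E:omega}
\frac1{2\pi}\le\liminf_{\tau\to\infty}\frac\omega{\log\tau}\le\limsup_{\tau\to\infty}\frac\omega{\log\tau}\le\frac1{2\mu}.
\end{equation}
\end{proposition}

\begin{proof}
We have $\omega(s)=\int_s^\infty(\lambda(s')/\lambda(s))^2\,ds'$. Fix $A>0$. By \eqref{E:monotone} and the bound $(1/b)_s\le Cb^6$, we have $b(s')\sim b(s)$ uniformly for $s\le s'\le s+A/b(s)$. On that interval, \eqref{E:ell} gives $\lambda(s')/\lambda(s)\sim e^{-b(s)(s'-s)}$. By the last bound in \eqref{E:foc2}, the rest of the integral is at most $Ce^{-2A}/b(s)$ for large $s$. As $A$ is arbitrary, $2b\omega\to1$.

\emph{The upper bound.} By \eqref{E:virial2},
$$(b^2e^{\mu/b})_s=(2b-\mu)e^{\mu/b}\,b_s\le C .$$
Hence $\mu/b\le(1+o(1))\log s$, that is, $\omega\le(1+o(1))(\log s)/(2\mu)$. Since $d\tau/ds=1/\omega$, it follows that $\tau\ge cs/\log s$ for large $s$. So $\log s\le(1+o(1))\log\tau$, which gives the upper bound.

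\emph{The lower bound.} We have $w=\omega^{1/4}e^{i\gamma}v(0)\sim W$, where $W=\sqrt2\,\omega^{1/4}e^{i\gamma}$. By \eqref{E:rough}, and since $\omega\to\infty$,
$$\Big|\frac{W_\tau}W\Big|=\Big|-\frac14-\frac\omega2\frac{\lambda_s}\lambda+i\omega\gamma_s\Big|\sim\omega .$$
Fix a large $\tau_0$, let $\tau_1\to\infty$, and put $\Omega=\omega(\tau_1)$. By \eqref{E:monotone} and $2b\omega\to1$, both $\omega$ and $|W_\tau/W|$ are at most $(1+o(1))\Omega$ on $[\tau_0,\tau_1]$. By the upper bound, $\Omega\le C\log\tau_1$.

Let $\chi$ be the continuous piecewise linear cutoff that is supported in $[\tau_0,\tau_1]$ and equals $1$ on $[\tau_0+1,\tau_1-1]$, and put $f=\chi W$. The two end intervals contribute $O(\Omega^{1/2})=o(\tau_1)$ to $\int|W|^2\,d\tau$. So, with norms in $L^2(d\tau)$,
$$\|f\|^2\ge\tau_1,\qquad\|w^{\tau_1}-f\|=o(\|f\|),\qquad\|f_\tau\|\le(1+o(1))\,\Omega\|f\| .$$
Fix $\vartheta>1$. By Chebyshev's inequality, the region $\xi>\vartheta\Omega$ carries a fraction at most $\vartheta^{-2}+o(1)$ of $\int|\hat f|^2$. Together with Lemma \ref{L:radiation}, this gives
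$$c_\vartheta\,\tau_1\le\int_{-\infty}^{\vartheta\Omega}|\widehat{w^{\tau_1}}|^2\,d\xi\le Ce^{2\pi\vartheta\Omega}$$
for all large $\tau_1$, with $c_\vartheta>0$. Take logarithms, send $\tau_1\to\infty$, and then send $\vartheta\searrow1$.
\end{proof}

\begin{lemma}\label{L:singular}
Let $m(R)=\int_{|x|\le R}|\psi^*|^2\,dx$ and $R(s)=\ell_-b^{-4}$. Then $m(R(s))\sim\frac14b(s)^2$.
\end{lemma}

\begin{proof}
Let $t_1$ be a late good time, and let $z$ be as in \eqref{E:core}. Sending $t\nearrow T$ there and using $r\to\psi^*$, we get
$$\|\psi^*-z(T)\|^2=\tfrac14b_1^2+O(b_1^4).$$
Let $0\le\chi\le1$ vanish for $|x|\le R_1/2$ and equal $1$ for $|x|\ge R_1$, with $|\chi'|\le C/R_1$. Away from the origin, $\psi-z$ is a free wave, so
$$\Big|\frac d{dt}\int\chi|\psi-z|^2\,dx\Big|\le\frac C{R_1}\|\psi-z\|\,\|(\psi-z)_x\|\le\frac C{R_1\rho}.$$
By \eqref{E:foc2}, the integral of the right side over $[t_1,T)$ is $O(b_1^3)$. At time $t_1$, $\int\chi|\psi-z|^2=O(b_1^3)$ by the decay of $Q_b$. Thus $\int_{|x|\ge R_1}|\psi^*-z(T)|^2=O(b_1^3)$. On the other hand,
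$$\int_{|x|\le R_1}|z(T)|^2\,dx\le R_1^2\|z_x\|^2\le Cb_1^{12}.$$
Hence $m(R_1)=\frac14b_1^2+O(b_1^3)$, which is the claim at good times.

For general $s$, the function $R$ decreases on $[s_-,s_+]$ by \eqref{E:foc1} and \eqref{E:good}. So $m(R(s_+))\le m(R(s))\le m(R(s_-))$, while $b(s_-)\le b(s)\le b(s_+)$. The claim follows.
\end{proof}

\section{Pseudoconformal or faster blow-up}\label{S:conformal}

In this section, $T<\infty$ and case (II) of Prop.~\ref{P:convergence} holds. Since $|b|\le K\rho$, the inequalities \eqref{E:ell} give
\begin{equation}\label{E:lipschitz}
(\ell_-)_t\le C,\qquad(\ell_+)_t\ge-C,\qquad\text{and hence}\qquad\rho(t)\le C(T-t).
\end{equation}
By \eqref{E:size}, $\|r_x\|^2\le C+C\lambda^{-2}\|\epsilon\|_\cH^2$. By \eqref{E:virial}, $c\lambda^{-2}\|\epsilon\|_\cH^2\le b_t+C$. Integrating, we obtain for $t$ near $T$
\begin{equation}\label{E:average}
\int_t^T\|r_x(t')\|^2\,dt'\le C(T-t).
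\end{equation}
So $r(t_n)$ is bounded in $H^1$ along some sequence $t_n\to T$, which we fix. Its weak limit is $\psi^*$. Hence $\psi^*\in H^1$ and $\psi^*(0)=0$. In particular, $|\psi^*(x)|^2=o(|x|)$ as $x\to0$.

The next lemma gives strong convergence outside a region slightly smaller than the self-similar one. Its proof separates incoming from outgoing waves, as in Killip, Tao, \& Vi\c{s}an \cite{KTV}.

\begin{lemma}\label{L:exterior}
Let $h=T-t$. As $h\searrow0$,
$$\int_{|x|\ge h^{0.52}}\Big(|\psi_x(t)-\psi_x^*|^2+h^{-1}|\psi(t)-\psi^*|^2\Big)\,dx\to0 .$$
\end{lemma}

\begin{proof}
Call a family of functions $f$ \emph{negligible} if $\int_{x\ge h^{0.52}}(|f_x|^2+h^{-1}|f|^2)\,dx\to0$. Put $N=h^{-0.55}$ and $L=h^{0.95}$. Let $\phi$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $\Pi_\pm$ be the Fourier multipliers with symbols $1-\phi(\pm k/N)$, and let $\Pi_0=1-\Pi_+-\Pi_-$. Put $\Psi^*=(\sgn x)\psi^*\in H^1$. For $x>0$,
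\begin{equation}\label{E:split}
\psi-\psi^*=(\Pi_0\Psi-\Psi^*)+(\Pi_++\Pi_-)(\Psi-\psi)+\Pi_+\psi+\Pi_-\psi .
\end{equation}
We show that each of the four terms is negligible.

\emph{Low frequencies.} Apply \eqref{E:green} on $[t,t']$, where $t'<T$, with
$$\zeta(x,\sigma)=e^{ik^2\sigma}\,k^{-1}\sin(kx)\,\phi(x/L).$$
Uniformly in $k$, we have $\|\zeta\|_{L^2(0,\infty)}\le CL^{3/2}$, and $\zeta_\sigma+i\zeta_{xx}$ is $O(L^{-1})$ and supported in $L\le x\le2L$. There $|\psi|\le CL^{1/2}(1+\|r_x\|)$, because $\rho\le Ch$ makes $B$ smaller than any power of $h$. By \eqref{E:average},
$$\Big|\int_t^{t'}q(\sigma)e^{ik^2\sigma}\,d\sigma\Big|\le CL^{3/2}+CL^{1/2}h\le CL^{3/2}.$$
Insert this in \eqref{E:duhamel} and take the weak limit $t'\nearrow T$. We get $|\hat\Psi(k,t)-e^{ik^2h}\hat\Psi^*(k)|\le C|k|L^{3/2}$ for a.e.\ $k$. Since $h^{-1}\le N^2$ and $N^5L^3=h^{0.1}$, the function $\Pi_0(\Psi(t)-e^{-ih\partial_x^2}\Psi^*)$ is negligible. The symbol of $\Pi_0e^{-ih\partial_x^2}-1$ is $O(\min(1,k^2h))$, so $\Pi_0e^{-ih\partial_x^2}\Psi^*-\Psi^*$ is negligible by dominated convergence. This handles the first term of \eqref{E:split}.

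\emph{High frequencies.} Consider the oscillatory integrals
$$\cK_\pm(x,u)=\frac1{2\pi}\int\big(1-\phi(\pm k/N)\big)e^{i(kx+k^2u)}\,dk,\qquad x>0,\quad\pm u\ge0 .$$
On the support of the integrand, $ku\ge0$. So the derivative $x+2ku$ of the phase satisfies $|\partial_k^j(x+2ku)^{-1}|\le C_jx^{-1}|k|^{-j}$. Repeated integration by parts gives, for every integer $p\ge5$,
\begin{equation}\label{E:kernel}
|\partial_x^j\partial_u^l\cK_\pm(x,u)|\le C_pN^4(Nx)^{-p},\qquad j,l\in\{0,1\}.
\end{equation}
Note that $Nx\ge h^{-0.03}$ for $x\ge h^{0.52}$. The function $\Psi-\psi$ is bounded in $L^2$ and supported in $x\le0$, so \eqref{E:kernel} with $u=0$ and $p$ large shows that the second term of \eqref{E:split} is negligible.

By \eqref{E:duhamel}, for $x>0$ and $\pm(t'-t)\ge0$,
$$\Pi_\pm\psi(t)=\Pi_\pm e^{i(t-t')\partial_x^2}\psi(t')-i\int_t^{t'}F(\sigma)\,\cK_\pm(x,\sigma-t)\,d\sigma .$$
By \eqref{E:weak} at scale $1$ and \eqref{E:kernel}, the integral and its $x$ derivative are $O(N^4(Nx)^{-p})$, uniformly in $t'$. For the sign $-$, take $t'=0$. For the sign $+$, take the weak limit $t'\nearrow T$. Up to negligible terms, we are left with $\Pi_-e^{it\partial_x^2}\psi_0$ and $\Pi_+e^{-ih\partial_x^2}\psi^*$. These are negligible because $\psi_0,\psi^*\in H^1$ and $N^2\ge h^{-1}$.
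\end{proof}

\begin{proposition}\label{P:conformal}
We have $r(t)\to\psi^*$ in $L^2$, and all the conclusions of Theorem \ref{T:rates}(2) hold.
\end{proposition}

\begin{proof}
By \eqref{E:Br},
\begin{equation}\label{E:massr}
M(\psi)=2+D^2-2\rho^2E+\|r\|^2 ,
\end{equation}
so $\|r(t)\|^2\to M(\psi)-2$. Along $t_n$, $r$ converges strongly in $L^2$, by the $H^1$ bound for $|x|\le1$ and by Lemma \ref{L:exterior} for $|x|\ge1$. Hence $\|\psi^*\|^2=M(\psi)-2$. Since $r(t)\rightharpoonup\psi^*$, the convergence is strong along all times.

To prove \eqref{E:conformal}, fix an even $a\in C_c^\infty(-2,2)$ with $0\le a\le x^2$ and $a=x^2$ on $[-1,1]$. Let $t_1$ be near $T$ and put
$$h=T-t_1,\qquad a_h(x)=h\,a(x/\sqrt h),\qquad I(t)=\int a_h|\psi(t)|^2\,dx .$$
The local virial identity \cite[\S2]{HL1} states that $I'=2\Im\int a_h'\bar\psi\psi_x$ and
\begin{align*}
I''&=4\int a_h''|\psi_x|^2-4|q|^4-\int a_h''''|\psi|^2\\
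&=16E-4\int(2-a_h'')|\psi_x|^2-\int a_h''''|\psi|^2 .
\end{align*}
Both integrands in the last line vanish for $|x|\le\sqrt h$. Using Lemma \ref{L:exterior} and $|\psi^*(x)|^2=o(|x|)$, we find that as $h\to0$, uniformly on $[t_1,T)$,
$$I''=16E-8\|\psi^*_x\|^2+o(1)=16\big(E-E(\psi^*)\big)+o(1).$$
For fixed $h$, insert $\psi=B+r$ in $I(t_n)$ and $I'(t_n)$. The terms involving $B$ tend to zero, since $\Im(\bar BB_x)=0$, $\|xB\|=\rho$, and $\int|x||B_x||r|\le C\rho\|r_x\|$. Therefore
$$\lim_nI(t_n)=\int a_h|\psi^*|^2=o(h^2),\qquad\lim_nI'(t_n)=2\Im\int a_h'\overline{\psi^*}\psi^*_x=o(h).$$
Integrating twice,
\begin{equation}\label{E:variance}
I(t_1)=8\big(E-E(\psi^*)\big)h^2+o(h^2).
\end{equation}

Let $S$ be the set of times at which $\|r_x(t)\|\le(T-t)^{-0.01}$, and suppose that $t_1\in S$. By Lemma \ref{L:exterior}, at time $t_1$,
$$\int a_h|r|^2\le Ch^{2.08}\|r_x\|^2+Ch\int_{h^{0.52}\le|x|\le2\sqrt h}\big(|\psi|^2+|B|^2\big)=o(h^2).$$
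Also $\int a_h|B|^2\sim\rho_1^2=O(h^2)$. So $I(t_1)=\rho_1^2+o(h^2)$. By \eqref{E:average}, the set $[T-h,T)\setminus S$ has measure $O(h^{1.02})$. In particular $S$ accumulates at $T$, and \eqref{E:variance} shows that $E\ge E(\psi^*)$ and that \eqref{E:conformal} holds along $S$. For any $t$ near $T$, there are $t'\le t\le t''$ in $S$ with $t''-t'=o(T-t)$. By \eqref{E:lipschitz},
$$\ell_-(t'')-o(T-t)\le\ell_-(t)\le\ell_-(t')+o(T-t).$$
Since $\ell_-\sim\rho$, \eqref{E:conformal} holds along all times.

Finally, suppose that $E\le0$. As $E\ge E(\psi^*)=\frac12\|\psi_x^*\|^2$, we get $\psi^*=0$, $E=0$, and $M(\psi)=2$. By \eqref{E:massr}, $r=0$. Then $\psi$ is a solitary wave, which contradicts $T<\infty$.
\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{T:profile}]
By Prop.~\ref{P:convergence}, $D\to0$ and (I) or (II) holds. The convergence \eqref{E:main1} is given by Lemma \ref{L:monotone} in case (I), and by Prop.~\ref{P:conformal} in case (II). The convergence \eqref{E:main2} follows from $D\to0$ and $\rho\|r\|_{L^\infty}^2\le\|r\|D$.
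\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rates}]
The bounds \eqref{E:omega} and \eqref{E:lipschitz} on $\rho$ are incompatible, whichever values of $\mu$ are used to obtain them. So if (II) holds for one $\mu$, we are in case (2) by Prop.~\ref{P:conformal}, and (I) holds for no $\mu$. Otherwise (I) holds for every $\mu<\pi$. Then $\omega\sim(T-t)/\rho^2$, which does not depend on $\mu$, and sending $\mu\nearrow\pi$ in \eqref{E:omega} gives \eqref{E:loglog}.

It follows that $b\sim\pi/\log\tau$. The function $R(s)$ in Lemma \ref{L:singular} is continuous and positive, it tends to $0$, and $|\log R(s)|\sim\tau/2$. So that lemma gives \eqref{E:singular}. In particular $\psi^*$ is unbounded, and hence $\psi^*\notin H^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:stable}]
If $E(\psi_0)<0$, then $T<\infty$ by \cite[Theorem 1.5]{HL1}, and case (2) of Theorem \ref{T:rates} is impossible. So \eqref{E:loglog} holds.

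For openness, let $\psi$ satisfy \eqref{E:loglog}, so that it is in case (I). Choose a late good time $t_1$. Then $b_1$ is as small as we wish, $b_1>K\rho_1$, and $D_1\le Cb_1$. Let $\tilde\psi$ be a solution whose data are close enough to $\psi_0$ in $H^1$. By continuous dependence, $|E(\tilde\psi)|<1$, $\tilde\psi$ exists up to $t_1$, $\tilde b_1>K\tilde\rho_1$, and $\tilde b_1$, $\tilde\rho_1$, $\tilde D_1$ are within a factor of $2$ of $b_1$, $\rho_1$, $D_1$.

As long as $\tilde\psi$ remains in the tube after $t_1$, Lemma \ref{L:focusing} gives $\tilde D^2\le Cb_1^{1/4}$ and $\tilde\rho\le4\rho_1$. If $t_1$ is late enough, these bounds imply $\tilde D,\tilde\rho\le\eta/2$. So $\tilde\psi$ stays in the tube for the rest of its lifespan $\tilde T$. By \eqref{E:foc2}, $t_1<\tilde T\le t_1+C\rho_1^2/b_1$. Thus $\tilde\psi$ blows up in case (I), and so it satisfies \eqref{E:loglog}. Since $\rho_1^2/b_1\to0$ as $t_1\nearrow T$, the blow-up time is continuous at $\psi_0$.
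\end{proof}

\end{document}
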